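\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vy}{\mathbf y}
\newcommand{\vi}{\mathbf i}

\begin{document}

\title[Multiple Character Sums over Small Sets]{On Multiple Character Sums over Small Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve on the trivial bound for multiplicative character sums modulo a prime $p$ with the arguments $a+b+cd$ and $a+b(c+d)$, for arbitrary sets of size slightly above $p^{1/4}$. For characters of bounded order we save a proportion of order $(\log p)^{-5}$. This follows from a similar result for bilinear sums over sets of cardinalities $U\ge V\gg(\log p)^5$, which holds once $U^2V\gg p(\log p)^7$. The proofs combine the polynomial method with a new zero estimate in many variables.
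\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and previous results}
Let $\chi$ be a multiplicative character of order $k\ge2$ of the prime field $\F_p$, with $\chi(0)=0$. For sets $\cA,\cB,\cC,\cD\subseteq\F_p^*$ of cardinalities $A,B,C,D$, and complex weights with
\begin{equation}\label{eq:weight}
|\alpha_a|\le1,\qquad |\beta_{b,c,d}|\le1,
\end{equation}
we study the sums
\begin{align*}
S_\chi(\cA,\cB,\cC,\cD;\alpha,\beta)&=\sum_{a\in\cA}\sum_{b\in\cB}\sum_{c\in\cC}\sum_{d\in\cD}\alpha_a\beta_{b,c,d}\,\chi(a+b+cd),\\
T_\chi(\cA,\cB,\cC,\cD;\alpha,\beta)&=\sum_{a\in\cA}\sum_{b\in\cB}\sum_{c\in\cC}\sum_{d\in\cD}\alpha_a\beta_{b,c,d}\,\chi(a+b(c+d)).
\end{align*}
They are closely tied to the bilinear sums
$$
S_\chi(\cU,\cV;\varphi,\psi)=\sum_{u\in\cU}\sum_{v\in\cV}\varphi_u\psi_v\chi(u+v),\qquad |\varphi_u|,|\psi_v|\le1,
$$
over sets $\cU,\cV\subseteq\F_p$ of cardinalities $U,V$. The Paley graph conjecture predicts a power saving in the latter sums whenever $U,V\ge p^\varepsilon$. By an argument of Karatsuba~\cite{Kar}, based on the Weil bound, this is true if
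\begin{equation}\label{eq:Kar}
U\ge p^{1/2+\varepsilon}\qquad\text{and}\qquad V\ge p^\varepsilon.
\end{equation}

Hanson~\cite{Han} showed that with four variables all the sets may be smaller than $p^{1/2}$. Shkredov and Shparlinski~\cite{ShkShp} then obtained a power saving for both quadrilinear sums when
\begin{equation}\label{eq:SS}
BCD\ge p^{1+\varepsilon},\qquad A\ge p^\varepsilon,\qquad \max\{B,C,D\}\le(BCD)^{1/2}.
\end{equation}
They also drew attention to the gap between such results and those for additive characters. For instance, Bourgain's bound~\cite{Bou} for multilinear exponential sums applies to sets of size at least $p^\varepsilon$ once the product of \emph{all} the cardinalities exceeds $p^{1+\varepsilon}$. In~\eqref{eq:SS} the factor $A$ is missing from the product. This is inherited from~\eqref{eq:Kar}, where a larger $V$ does not allow a smaller $U$.

For smaller sets it is already hard to show that the trivial bound is not attained. Suppose that $\cU+\cV$ lies in a coset of a proper subgroup of $\F_p^*$ of order $t$. Hanson and Petridis~\cite{HanPet} proved that $UV\le t$. Recently Cochrane~\cite{Coch} broke the square root barrier in this problem by showing that
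\begin{equation}\label{eq:Coch}
\min\{U,V\}<10\,t^{2/5}.
\end{equation}

Here we show that $U^2V\le t^{1+o(1)}$ unless one of the sets is extremely small, and we allow weights and exceptional pairs. For the purpose of beating the trivial bound, this puts the factor $A$ back into~\eqref{eq:SS}. Our saving is only a small proportion of the trivial bound. We do not prove a bound of the form $o(UV)$ or $o(ABCD)$ in any new range.

\subsection{General notation}
We write $F\ll G$ or $G\gg F$ if $|F|$ is at most an absolute constant times $G$. The letter $\kappa$ denotes a large absolute constant, which may differ from one theorem to another. We put $(z)_r=z(z-1)\cdots(z-r+1)$, with $(z)_0=1$.

\subsection{Main results}
As in~\cite{ShkShp}, we assume that $BCD\le p^2$. We set
$$
M=\max\{B,C,D\},\qquad X=\min\left\{(BCD)^{1/2},\,BCD/M\right\}.
$$

\begin{theorem}\label{thm:ST}
There is an absolute constant $\kappa$ such that if
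$$
\min\{A,X\}\ge\kappa(\log p)^5\qquad\text{and}\qquad AX\max\{A,X\}\ge\kappa\,\frac pk(\log p)^7,
$$
then for any weights satisfying~\eqref{eq:weight} we have
$$
|S_\chi(\cA,\cB,\cC,\cD;\alpha,\beta)|\le\left(1-\frac1{\kappa k^2(\log p)^5}\right)ABCD,
$$
and the same bound holds for $T_\chi(\cA,\cB,\cC,\cD;\alpha,\beta)$.
\end{theorem}

If $M\le(BCD)^{1/2}$, then the second condition holds as soon as
$$
ABCD\ge\kappa p(\log p)^7,
$$
which is of the same shape as Bourgain's condition. For four sets of equal size the exponent is thus $1/4$, while~\eqref{eq:SS} corresponds to $1/3$.

We derive Theorem~\ref{thm:ST} from a bound on bilinear sums.

\begin{theorem}\label{thm:bilin}
There is an absolute constant $\kappa$ such that if
$$
\min\{U,V\}\ge\kappa(\log p)^5\qquad\text{and}\qquad UV\max\{U,V\}\ge\kappa\,\frac pk(\log p)^7,
$$
then for any weights with $|\varphi_u|,|\psi_v|\le1$ we have
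$$
|S_\chi(\cU,\cV;\varphi,\psi)|\le\left(1-\frac1{\kappa k^2(\log p)^5}\right)UV.
$$
\end{theorem}

Hence for $V=p^{\delta}$, with any fixed $0<\delta\le1/3$, the exponent $1/2$ of~\eqref{eq:Kar} is replaced with $(1-\delta)/2$. Behind both theorems is the following algebraic statement.

\begin{theorem}\label{thm:alg}
There is an absolute constant $\kappa$ with the following property. Let $1\le t<p/2$ and $d\ge0$ be integers, and let $\lambda_u,\mu_v\in\F_p^*$ for $u\in\cU$, $v\in\cV$. Assume that for each $u\in\cU$ we have
\begin{equation}\label{eq:hyp}
(u+v)^t=\lambda_u\mu_v
\end{equation}
for all but at most $d$ elements $v\in\cV$. If $U\ge2$ and $V\ge\kappa(d+1)(\log 2t)^5$, then
$$
U^2V\ll t(\log 2t)^7.
$$
\end{theorem}

For example, let $\cG$ be a proper subgroup of $\F_p^*$ of order $t$. Then for any set $\cV$ with $V\ge\kappa(\log2t)^5$ we obtain
$$
\#\bigcap_{v\in\cV}(\cG-v)\ll 1+(t/V)^{1/2}(\log 2t)^{7/2}.
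$$
The bounds of Shkredov and Vyugin~\cite{ShkVyu} for a fixed number of shifts have exponents that decrease to $1/2$ as this number grows. At the other end, for $U=V$, Theorem~\ref{thm:alg} replaces the exponent $2/5$ in~\eqref{eq:Coch} with $1/3+o(1)$.

Our proof follows the plan of Cochrane~\cite{Coch}, who works with a product of two powers. From that paper we take the construction of the auxiliary function, the recurrence which makes it efficient, the multiplication of relations by differentiation, and the idea of refuting a relation of low degree through its poles and a Wronskian. The main new ingredient is Lemma~\ref{lem:free}, which treats any number of factors by induction. It lets us use derivatives of order far larger than $V^2$. We also make the argument work with arbitrary $\mu_v$ and with exceptional pairs. For the latter we use error locator polynomials, as in the decoding algorithm of Welch and Berlekamp~\cite{WB}.

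\section{Preliminaries}

\subsection{Background from arithmetic combinatorics}
Let $I$ and $J$ count the pairs of triples in $\cB\times\cC\times\cD$ with
$$
b_1+c_1d_1=b_2+c_2d_2\qquad\text{and}\qquad b_1(c_1+d_1)=b_2(c_2+d_2),
$$
respectively. The next bounds come from~\cite{RNRS} and~\cite{AYMRS,PetShp}, and rest on Rudnev's incidence theorem~\cite{Rud}. We quote them in the form of~\cite[Lemmas~2.1 and~2.2]{ShkShp}.

\begin{lemma}\label{lem:energy}
If $\cB,\cC,\cD\subseteq\F_p^*$ and $BCD\le p^2$, then
$$
I,\,J\ll(BCD)^{3/2}+BCDM.
$$
\end{lemma}

\subsection{Zeros of Wronskians}
The following is a special case of a result of Guruswami and Kopparty~\cite{GurKop}, see also~\cite[Section~4.3]{Coch}.

\begin{lemma}\label{lem:Wr}
Let $G\in\F_p[Z,y]$ be nonzero, with $\deg_yG<E$ and $\deg_ZG<\sigma\le p$. Assume that $(Z+b)^w$ divides $G(Z,b)$ for $L$ distinct $b\in\F_p$, where $L,w\ge2E$. Then $Lw<4E\sigma$.
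\end{lemma}

\begin{proof}
The coefficients of $G$ as a polynomial in $y$ span a subspace of $\F_p[Z]$ of dimension at most $E$. Choose a basis whose elements have distinct degrees. These degrees are distinct modulo $p$, so a comparison of leading terms with a Vandermonde determinant shows that the Wronskian of the basis is nonzero. Its degree is less than $E\sigma$.

For more than $L/2$ of the given $b$ we have $G(Z,b)\ne0$. Including $G(Z,b)$ in a basis, we see that the Wronskian vanishes at $-b$ to order at least $w-E+1>w/2$. Thus $Lw/4<E\sigma$.
\end{proof}

\subsection{Derivatives of products of powers}
Until the end of Section~\ref{sec:alg}, we fix an integer $t$ with $1\le t<p/2$. Let $\K=\F_p(Z)$, let $\vy=(y_0,\ldots,y_l)$ be further variables, and let $\partial=\partial/\partial Z$. Define
$$
P_l=\prod_{j=0}^l(Z+y_j),\qquad W_l=P_l^{-t}.
$$
By the Leibniz rule, $\partial^rW_l$ is an $\F_p$-linear combination of the products $\prod_j(Z+y_j)^{-t-r_j}$ with $r_j\ge0$ and $r_0+\cdots+r_l=r$. Therefore, for $0\le r\le R$,
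\begin{equation}\label{eq:deg}
P_l^{t+R}\partial^rW_l\in\F_p[Z,\vy],\qquad \deg_Z\left(P_l^{t+R}\partial^rW_l\right)\le(l+1)R.
\end{equation}

Let $\cM(R;e_0,\ldots,e_l)$ be the $\F_p[Z]$-module generated by the functions
\begin{equation}\label{eq:gens}
y_0^{i_0}\cdots y_l^{i_l}\,\partial^rW_l,\qquad 0\le r<R,\quad 0\le i_j<e_j.
\end{equation}
For $l=1$, the next lemma is in~\cite[Section~3.2]{Coch}.

\begin{lemma}\label{lem:gens}
The module $\cM(R;e_0,\ldots,e_l)$ is generated by at most
$$
e_0\cdots e_l\left(1+\frac R{e_0}+\cdots+\frac R{e_l}\right)
$$
of the functions~\eqref{eq:gens}.
\end{lemma}

\begin{proof}
It is enough to show that the functions with $r=0$ or $\min_ji_j=0$ generate the module. Let $r\ge1$. Applying $\partial^{r-1}$ to the identity $P_l\,\partial W_l=-t(\partial P_l)W_l$, we get
$$
P_l\,\partial^rW_l=\sum_{s<r}\gamma_s(\partial^{r-s}P_l)\,\partial^sW_l,\qquad\gamma_s\in\F_p.
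$$
The polynomial $P_l$ and its derivatives have degree at most one in each $y_j$, and $y_0\cdots y_l$ occurs in $P_l$ with coefficient $1$. If all $i_j\ge1$, we multiply by $\prod_jy_j^{i_j-1}$. This expresses the function~\eqref{eq:gens} through others of the same kind, in which none of $r,i_0,\ldots,i_l$ has increased and at least one has decreased. The result follows by induction.
\end{proof}

For a nonzero $F\in\K(\vy)$, let $\omega(F)$ be the exponent of $Z+y_0$ in its factorisation. Clearly,
\begin{equation}\label{eq:val1}
\partial F\ne0\quad\text{and}\quad\omega(\partial F)=\omega(F)-1\qquad\text{if }p\nmid\omega(F).
\end{equation}
Each element of $\cM(R;e_0,\ldots,e_l)$ is a Laurent polynomial in $Z+y_0$ over $\K(y_1,\ldots,y_l)$, with exponents between $-t-R+1$ and $-t+e_0-1$. So every nonzero element $F$ of this module satisfies
\begin{equation}\label{eq:val2}
-t-R<\omega(F)<-t+e_0.
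\end{equation}

\section{A zero estimate}

\subsection{Free sets of exponents}
Let $n,E\ge1$ be integers, and let $\cV_0,\ldots,\cV_{n-1}\subseteq\F_p$ be pairwise disjoint sets, each of cardinality
$$
L=512n^2E.
$$
For $0\le l<n$ we put
$$
\cY_l=\cV_0\times\cdots\times\cV_l,\qquad R_l=2^{l+3}E.
$$
We call a set $\cI\subseteq\{0,\ldots,E-1\}^l$ \emph{free} if the functions
\begin{equation}\label{eq:free}
y_1^{i_1}\cdots y_l^{i_l}\,\partial^rW_l,\qquad \vi=(i_1,\ldots,i_l)\in\cI,\quad0\le r<R_l,
\end{equation}
viewed as maps $\cY_l\to\K$, are linearly independent over $\K$. Note that the monomials in~\eqref{eq:free} do not involve $y_0$.

\begin{lemma}\label{lem:free}
If $0\le l<n$ and $16n^2R_l\le t$, then there is a free set $\cI\subseteq\{0,\ldots,E-1\}^l$ with
$$
\#\cI\ge\left(1-\frac1{2n}\right)^lE^l\ge\frac12E^l.
$$
\end{lemma}

The rest of this section is devoted to the proof, which is by induction on $l$. For $l=0$ the only exponent vector is the empty one. The functions~\eqref{eq:free} are then $(-t)_r(Z+y_0)^{-t-r}$, and $(-t)_r\ne0$ in $\F_p$ since $t+R_0<p$. As $R_0\le L$, they are independent by the Vandermonde formula.

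Now let $l\ge1$, and let $\cI$ be a free set provided by the lemma for $l-1$. Put $\rho=\#\cI$ and
$$
w=R_{l-1}/4,\qquad R=16w=2R_l,\qquad\sigma=8n^2R.
$$
Then
\begin{equation}\label{eq:par}
w\ge2E,\qquad R\le\sigma\le t<p/2,\qquad Lw=4E\sigma.
\end{equation}
Let $\cI^*=\cI\times\{0,\ldots,E-1\}$. By a \emph{relation} we mean an operator
$$
\cL=\sum_{r<R}\pi_r\partial^r,\qquad\pi_r\in\K[y_1,\ldots,y_l],
$$
such that all monomials of the $\pi_r$ have exponents in $\cI^*$ and $\cL W_l$ vanishes on $\cY_l$. Let $\nu$ be the dimension over $\K$ of the space of relations. For $q<R$, let $\cN_q$ be the $\F_p$-space of relations of order at most $q$ whose coefficients are polynomials in $Z$ of degree less than $\sigma$. In particular, $\cN_{-1}=\{0\}$.

\subsection{Relations of low degree}
We claim that
\begin{equation}\label{eq:window}
\dim\cN_q-\dim\cN_{q-w}\le16lw^2\rho,\qquad w-1\le q<R.
\end{equation}

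Since $\cI$ is free, we can choose $4w\rho$ points of $\cY_{l-1}$ at which the values of the $4w\rho$ functions
$$
y_1^{i_1}\cdots y_{l-1}^{i_{l-1}}P_{l-1}^{t+4w}\partial^hW_{l-1},\qquad\vi\in\cI,\quad0\le h<4w,
$$
form a nonsingular matrix $\mathbf M$, with rows indexed by the points. By~\eqref{eq:deg}, its entries lie in $\F_p[Z]$ and
\begin{equation}\label{eq:det}
\deg\det\mathbf M\le16lw^2\rho.
\end{equation}

Take $\cL\in\cN_q$ and $b\in\cV_l$. Write $\xi=Z+b$, and let $\pi_{r,b}$ be the result of setting $y_l=b$ in $\pi_r$. Consider the operator
$$
\cL_b=\xi^{t+q}\sum_{r=0}^q\pi_{r,b}\,\partial^r\circ\xi^{-t}=\sum_{h\ge0}g_h\partial^h,
$$
where
$$
g_h=\sum_{r=h}^q\binom rh(-t)_{r-h}\,\xi^{q-r+h}\pi_{r,b}.
$$
Each $g_h$ is a polynomial divisible by $\xi^h$, and its monomials in $y_1,\ldots,y_{l-1}$ have exponents in $\cI$. Moreover, $\cL_bW_{l-1}$ vanishes on $\cY_{l-1}$.

The sets $\cV_j$ are disjoint, so at the points of $\cY_{l-1}$ the functions $\partial^hW_{l-1}$ have no pole at $Z=-b$. Modulo $\xi^{4w}$ we may therefore drop the terms with $h\ge4w$. The vector $\mathbf g_b\in\F_p[Z]^{4w\rho}$ of the coefficients of $g_0,\ldots,g_{4w-1}$ thus satisfies
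$$
\mathbf M\mathbf g_b\equiv0\pmod{\xi^{4w}}.
$$
By the Smith normal form, the solutions of this congruence modulo $\xi^{4w}$ form an $\F_p$-space whose dimension is at most the order of $\det\mathbf M$ at $Z=-b$. We sum over $b$ and use~\eqref{eq:det}. It follows that the conditions
\begin{equation}\label{eq:cond}
\mathbf g_b\equiv0\pmod{(Z+b)^{4w}}\qquad\text{for all }b\in\cV_l
\end{equation}
define a subspace of $\cN_q$ of codimension at most $16lw^2\rho$. To prove~\eqref{eq:window}, we show that this subspace lies in $\cN_{q-w}$.

Assume~\eqref{eq:cond} and fix $b\in\cV_l$. Now every $g_h$ is divisible by $\xi^{4w}$, and hence so is
$$
\cL_b(\xi^j)=\xi^j\sum_{s=0}^q(j-t)_{q-s}\,\xi^s\pi_{q-s,b},\qquad j\ge0.
$$
With $s_0=\min\{q,2w-1\}$, this gives
\begin{equation}\label{eq:system}
\sum_{s=0}^{s_0}(j-t)_{q-s}\,\xi^s\pi_{q-s,b}\equiv0\pmod{\xi^{2w}},\qquad0\le j\le s_0.
\end{equation}
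We have
$$
(j-t)_{q-s}=(j-t)_{q-s_0}\,(j-t-q+s_0)_{s_0-s}.
$$
The first factor does not depend on $s$. By~\eqref{eq:par} it is a product of integers strictly between $-p$ and $0$, so it is nonzero in $\F_p$. The second factor is a monic polynomial in $j$ of degree $s_0-s$. Hence the matrix of the system~\eqref{eq:system} is invertible over $\F_p$, and $\xi^{2w}$ divides $\xi^s\pi_{q-s,b}$ for all $s\le s_0$. In particular,
$$
(Z+b)^w\mid\pi_{q-s,b},\qquad0\le s<w,\quad b\in\cV_l.
$$
We apply Lemma~\ref{lem:Wr} to the coefficient in $\pi_{q-s}$ of each monomial in $y_1,\ldots,y_{l-1}$. As $Lw=4E\sigma$, all these coefficients vanish. Thus $\cL\in\cN_{q-w}$, which proves~\eqref{eq:window}.

Summing~\eqref{eq:window} over $q=w-1,2w-1,\ldots,16w-1$, we arrive at
\begin{equation}\label{eq:upper}
\dim\cN_{R-1}\le lR^2\rho.
\end{equation}

\subsection{Completing the induction}
The relations form the kernel of a matrix over $\K$ with $R\rho E$ columns and of rank $R\rho E-\nu$. By~\eqref{eq:deg}, we can scale its rows so that all entries are polynomials of degree at most $nR$. For a vector of polynomials of degree less than $\sigma$, membership of the kernel then amounts to at most $(R\rho E-\nu)(\sigma+nR)$ linear conditions over $\F_p$. Hence
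$$
\dim\cN_{R-1}\ge\nu\sigma-nR^2\rho E.
$$
Together with~\eqref{eq:upper}, this yields
\begin{equation}\label{eq:nu}
\nu\le\frac{2nR^2\rho E}{\sigma}=\frac{R\rho E}{4n}.
\end{equation}

Order the pairs $(r,\vi)$ lexicographically, with $r$ compared first. The \emph{leading pair} of a nonzero relation is the largest pair that has a nonzero coefficient. Call $\vi\in\cI^*$ \emph{bad} if $(r,\vi)$ is the leading pair of a relation $\cL$ for some $r<R/2$. In this case the operators $\partial^j\circ\cL$, $0\le j<R/2$, are relations with the leading pairs $(r+j,\vi)$. Relations with distinct leading pairs are independent. So by~\eqref{eq:nu} there are at most
$$
\frac{2\nu}{R}\le\frac{\#\cI^*}{2n}
$$
bad elements. No nonzero relation of order less than $R/2=R_l$ is supported on the remaining elements of $\cI^*$. They therefore form a free set of the required size, and Lemma~\ref{lem:free} is proved.\qed

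\section{Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

\subsection{Choice of parameters}
Let $n=\lceil\log_2(2t)\rceil$ and $\kappa_0=2^{20}$. It suffices to derive a contradiction from
\begin{equation}\label{eq:contra}
V\ge\kappa_0n^5(d+1),\qquad U^2V>2\kappa_0^2\,tn^7.
\end{equation}
For distinct $u,u'\in\cU$, the nonzero polynomial $\lambda_{u'}(u+y)^t-\lambda_u(u'+y)^t$ has at least $V-2d\ge V/2$ roots. Thus $V\le2t$, and so $U\ge\kappa_0n^3$. We define
$$
H=\left\lceil\frac{4nt}U\right\rceil,\qquad e=4n(d+1)+\left\lceil\frac{8n^2H}U\right\rceil,\qquad E=16ne.
$$
Then $e\le6n(d+1)+32n^3t/U^2$, and~\eqref{eq:contra} gives $n^4e\le7V/\kappa_0$. Using also $n^2\le V/\kappa_0\le2t/\kappa_0$, we obtain
\begin{equation}\label{eq:sizes}
512n^3E\le V,\qquad128n^2E\le t,\qquad256n^2H\le t.
\end{equation}
By the first inequality, we can choose disjoint sets $\cV_0,\ldots,\cV_{n-1}\subseteq\cV$, each of cardinality $512n^2E$.

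Let $l\ge0$ be the least integer with $2^lE\ge H$. Since $H\le t\le2^{n-1}$, we have $l<n$. In this section we write $R=R_l=2^{l+3}E$. Then $R\le\max\{8E,16H\}$, and by~\eqref{eq:sizes},
\begin{equation}\label{eq:R}
8\max\{E,H\}\le R\le\frac t{16n^2}.
\end{equation}
In particular, Lemma~\ref{lem:free} applies.

\subsection{The auxiliary function}
Consider the polynomials $Q\in\F_p[Z,y_0,\ldots,y_l]$ with
$$
\deg_{y_j}Q<e\quad(0\le j\le l),\qquad\deg_ZQ<UH-n(t+H).
$$
As $nt\le UH/4$ and $n\le U/8$, they form a space of dimension at least $\frac58UHe^{l+1}$. We impose two sets of linear conditions on $Q$.

For $u\in\cU$, let $\Lambda_u(y)$ be the product of $y-v$ over the at most $d$ elements $v\in\cV$ for which~\eqref{eq:hyp} fails. Our first requirement is that, for every $u\in\cU$, the first $H$ coefficients of $Q$ in powers of $Z-u$ be divisible by $\Lambda_u(y_0)\cdots\Lambda_u(y_l)$. The number of these conditions is at most
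$$
UH\left(e^{l+1}-(e-d)^{l+1}\right)\le UHnde^l\le\tfrac14UHe^{l+1}.
$$

Next, let $G_1,\ldots,G_g$ be the generators of $\cM(H;e,\ldots,e)$ given by Lemma~\ref{lem:gens}, so that $g\le e^{l+1}(1+nH/e)$. Since $H<p$, for each $u\in\cU$ we can write
$$
\lambda_u^{l+1}Q\sum_{r<H}\frac{(u-Z)^r}{r!}\partial^rW_l=\sum_{i=1}^gf_{u,i}G_i,
$$
with $f_{u,i}\in\F_p[Z]$ depending linearly on $Q$. Let $f_i$ be the polynomial of degree less than $UH$ with $f_i\equiv f_{u,i}\pmod{(Z-u)^H}$ for all $u\in\cU$. Our second requirement is that $\deg f_i<UH-nH$ for all $i$. The number of these conditions is at most
$$
nHg\le He^{l+1}\left(n+n^2H/e\right)\le\tfrac14UHe^{l+1}.
$$

Hence some $Q\ne0$ meets both requirements. We fix it and put
$$
\Phi=\sum_{i=1}^gf_iG_i\in\cM(H;e,\ldots,e).
$$
Now specialise $\vy$ to a point of $\cY_l$, and let $\mu=\mu_{y_0}\cdots\mu_{y_l}$. By~\eqref{eq:deg} and our degree bounds,
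$$
F=P_l^{t+H}\left(\mu^{-1}Q-\Phi\right)
$$
is a polynomial in $Z$ of degree less than $UH$. For each $u\in\cU$ we have
$$
F\equiv Q\cdot P_l^{t+H}\left(\mu^{-1}-\lambda_u^{l+1}\sum_{r<H}\frac{(u-Z)^r}{r!}\partial^rW_l\right)\pmod{(Z-u)^H},
$$
where the cofactor of $Q$ is a polynomial. If~\eqref{eq:hyp} fails for some pair $(u,y_j)$, then $(Z-u)^H$ divides $Q$. Otherwise $W_l$ is regular at $Z=u$ and takes the value $\lambda_u^{-l-1}\mu^{-1}$ there. In this case $(Z-u)^H$ divides the cofactor, by Taylor's formula.

Thus $F$ has at least $UH$ roots counted with multiplicity, and so $F=0$. In other words, at each point of $\cY_l$,
\begin{equation}\label{eq:prop}
\Phi=\mu^{-1}Q.
\end{equation}
The polynomial $Q$ does not vanish on all of $\cY_l$, because $e\le\#\cV_j$ for each $j$. Therefore $\Phi\ne0$ in $\K(\vy)$.

To eliminate $\mu$, we define
$$
\Psi=Q\,\partial\Phi-\Phi\,\partial Q=Q^2\,\partial(\Phi/Q)\in\cM(H+1;2e,\ldots,2e).
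$$
Since $\mu$ does not depend on $Z$, it follows from~\eqref{eq:prop} that $\Psi$ vanishes on $\cY_l$. We have $0\le\omega(Q)<e$, so~\eqref{eq:val2} and~\eqref{eq:R} give
$$
-p<-t-H-e<\omega(\Phi/Q)<-t+e<0.
$$
Hence $\Psi\ne0$ by~\eqref{eq:val1}.

\subsection{Comparing dimensions}
Let $\mathcal F$ be the $\K$-span of the module $\cM(R;2e,E,\ldots,E)$. By Lemma~\ref{lem:gens},
$$
\dim\mathcal F\le RE^l\left(1+\frac{2e}R+\frac{2el}E\right).
$$
The functions
$$
y_1^{i_1}\cdots y_l^{i_l}\,\partial^s\Psi,\qquad0\le i_j<E-2e,\quad0\le s<R-H,
$$
belong to $\mathcal F$ and vanish on $\cY_l$. From~\eqref{eq:val1}, \eqref{eq:val2} and~\eqref{eq:R} we get $\omega(\partial^s\Psi)=\omega(\Psi)-s$ for these $s$. So the $\partial^s\Psi$ are linearly independent over $\K(y_1,\ldots,y_l)$, and the above functions are linearly independent over $\K$. Their number is
$$
(R-H)(E-2e)^l\ge RE^l\left(1-\frac HR-\frac{2el}E\right).
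$$
Consequently, the restriction of $\mathcal F$ to $\cY_l$ has dimension at most
$$
RE^l\left(\frac{2e}R+\frac HR+\frac{4el}E\right)\le RE^l\left(\frac1{64}+\frac18+\frac14\right)<\frac12RE^l.
$$
However, $\mathcal F$ contains the functions~\eqref{eq:free}, so by Lemma~\ref{lem:free} this dimension is at least $RE^l/2$. This contradiction completes the proof.\qed

\section{Proofs of Theorems~\ref{thm:ST} and~\ref{thm:bilin}}

\subsection{Bound on $S_\chi(\cU,\cV;\varphi,\psi)$}
We may assume that $U\ge V$. Put $t=(p-1)/k$ and $\eta=1/(\kappa k^2(\log p)^5)$. Suppose that the bound of Theorem~\ref{thm:bilin} fails. After multiplying $\varphi$ by a complex number of modulus one, the terms $z_{u,v}=\varphi_u\psi_v\chi(u+v)$ satisfy
$$
\sum_{u\in\cU}\sum_{v\in\cV}|1-z_{u,v}|^2\le2\sum_{u\in\cU}\sum_{v\in\cV}(1-\operatorname{Re}z_{u,v})<2\eta UV.
$$
Call $(u,v)$ \emph{good} if $|1-z_{u,v}|<1/k$. For such a pair we have $z_{u,v}\ne0$ and $|\arg z_{u,v}|<\pi/(2k)$. Fewer than $2k^2\eta UV$ pairs are not good. Hence there is a set $\cU_0\subseteq\cU$ of at least $U/2$ elements, each of which lies in at most $4k^2\eta V$ pairs that are not good.

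Fix $u_0\in\cU_0$. Let $u\in\cU_0$, and let $v,v'\in\cV$ form good pairs with both $u$ and $u_0$. The product
$$
z_{u,v}\,\overline{z_{u_0,v}}\;\overline{z_{u,v'}}\,z_{u_0,v'}
$$
is a positive multiple of the $k$th root of unity
$$
\chi\left(\frac{(u+v)(u_0+v')}{(u_0+v)(u+v')}\right).
$$
Its argument is less than $2\pi/k$ in absolute value, so this root of unity is $1$. The kernel of $\chi$ has order $t$, and we conclude that $\lambda_u=(u+v)^t/(u_0+v)^t$ is the same for all such $v$.

Put $\mu_v=(u_0+v)^t$ if $v\ne-u_0$, and $\mu_v=1$ otherwise. Then~\eqref{eq:hyp} holds for $\cU_0$ and $\cV$ with $d=\lfloor8k^2\eta V\rfloor$, and
$$
d+1\le\frac{9V}{\kappa(\log p)^5}.
$$
If $\kappa$ is large enough, Theorem~\ref{thm:alg} applies and gives $U^2V\ll t(\log p)^7$, with an implied constant independent of $\kappa$. For large $\kappa$ this contradicts our assumption, and Theorem~\ref{thm:bilin} follows.\qed

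\subsection{Bounds on the quadrilinear sums}
Let $\eta$ be as above, with the constant of Theorem~\ref{thm:bilin}, and define
$$
\cU=\left\{u\in\F_p:\ \left|\sum_{a\in\cA}\alpha_a\chi(a+u)\right|>(1-\eta)A\right\}.
$$
Suppose that
$$
|S_\chi(\cA,\cB,\cC,\cD;\alpha,\beta)|>(1-\eta/2)ABCD.
$$
Then $b+cd\in\cU$ for at least half of the triples $(b,c,d)$. The Cauchy inequality and Lemma~\ref{lem:energy} give
$$
U\ge\frac{(BCD)^2}{4I}\gg X.
$$
If the constant of Theorem~\ref{thm:ST} is large enough, the sets $\cU$ and $\cA$ thus satisfy the conditions of Theorem~\ref{thm:bilin}. But for suitable weights $\varphi_u$ of modulus one we have $S_\chi(\cU,\cA;\varphi,\alpha)>(1-\eta)UA$, which is impossible.

For $T_\chi(\cA,\cB,\cC,\cD;\alpha,\beta)$ we argue in the same way, with $b(c+d)$ and $J$ in place of $b+cd$ and $I$. This proves Theorem~\ref{thm:ST}.\qed

\section{Comments}

Take $\chi$ to be the Legendre symbol and all weights equal to $1$. At most $BCD$ quadruples satisfy $a+b+cd=0$. Hence, under the conditions of Theorem~\ref{thm:ST} with a possibly larger $\kappa$, the number of quadruples for which $a+b+cd$ is a quadratic residue is $\gg ABCD(\log p)^{-5}$. The same holds for nonresidues, and for $a+b(c+d)$.

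The shape of the expression $b+cd$ enters only through Lemma~\ref{lem:energy}. Our argument therefore applies to $\chi(a+f(b_1,\ldots,b_s))$ whenever one can bound the number of coincidences between the values of $f$. One only has to replace $X$ with the reciprocal of the probability that two independent random values of $f$ are equal.

Some lower bound of logarithmic size on $\min\{U,V\}$ is necessary in Theorem~\ref{thm:bilin}. Indeed, for the Legendre symbol at least $(p-V)2^{-V}$ shifts $u$ give the same vector of signs $(\chi(u+v))_{v\in\cV}$. With this vector as $\psi$, the trivial bound is attained.

The primality of $p$ is used in Lemma~\ref{lem:Wr}, in solving~\eqref{eq:system}, in Taylor's formula and in~\eqref{eq:val1}. Some such use is unavoidable, since the quadratic character of $\F_{p^2}$ is trivial on $\F_p^*$.

Finally, the polynomials $\Lambda_u$ force $e>d$, while Lemma~\ref{lem:free} needs $e$ to be much smaller than $V$. This is why we can handle only a small proportion of exceptional pairs. To prove that $S_\chi(\cU,\cV;\varphi,\psi)=o(UV)$ for the Legendre symbol, one would have to allow any proportion below $1/2$. We leave this as an open question.

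\end{document}
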